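\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Closed manifolds without minimal hyperspheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the existence theorems for minimal two-spheres in three-manifolds do not extend to hyperspheres in any dimension $d \geq 4$.
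There are closed $d$-manifolds with an essential embedded hypersphere which, for an open set of metrics, contain no closed simply connected minimal hypersurface.
There are also metrics of nonnegative curvature on $\Sp^d$ with no embedded minimal hypersphere of Morse index below a prescribed bound.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

This paper is concerned with \textit{minimal hyperspheres}, that is, immersions of $\Sp^{d-1}$ into a Riemannian $d$-manifold with vanishing mean curvature.
On a surface these are the closed geodesics, and in a three-manifold they are the minimal two-spheres.
In both cases their existence can be read off the topology of the ambient space, whatever its metric may be.
We ask whether this remains so when $d \geq 4$.

The three-dimensional picture is as follows.
Sacks--Uhlenbeck \cite{SU81} proved that a closed Riemannian manifold with nontrivial second homotopy group contains an essential branched minimal two-sphere.
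In dimension three, the \textit{sphere theorem} of Meeks--Yau \cite{MY80} states that an essential sphere of least area is either embedded or a double cover of an embedded projective plane, and Meeks--Simon--Yau \cite{MSY82} obtained such spheres by minimising in isotopy classes.
On $\Sp^3$, where there is nothing to minimise, the min-max theory of Simon--Smith \cite{Smi82, CDL03} produces for every metric an embedded minimal two-sphere, which can be taken of Morse index at most one (see \cite{MN12, HK19}).
For the number of such spheres we refer to Wang--Zhou \cite{WZ23, WZ26}.

Much less is known in higher dimensions.
Hsiang \cite{Hsi83} and Hsiang--Hsiang--Tomter \cite{HHT88} constructed minimal hyperspheres in certain symmetric spaces by solving ordinary differential equations, and Wang--Wang--Zhou \cite{WWZ26} recently obtained one in the round $\Sp^4$ by equivariant min-max.
A finite-dimensional reduction onto the space of equators, due to White \cite{Whi91}, gives embedded minimal hyperspheres of bounded index for all metrics near the round one.
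Minimisation, on the other hand, no longer controls the topology.
White \cite{Whi84} showed that, for domains of dimension at least three, the least area in a homotopy class is determined by a homology class in a covering space.
This explains why the proofs of the sphere theorem break down.
It does not refute the existence of a minimal hypersphere, which could still be present as an unstable critical point, and we are not aware of an earlier answer to this question.

Our first theorem gives a negative answer in every dimension.

\begin{thm}\label{thm:sum}
Let $d \geq 4$, and let $M = X_- \# X_+$ be a connected sum of two closed $d$-manifolds admitting metrics of negative sectional curvature.
Then there is a nonempty set of smooth metrics $g$ on $M$, open in the $C^3$ topology, such that no closed simply connected $(d-1)$-manifold admits a minimal immersion into $(M,g)$.
In particular, $(M,g)$ contains no minimal hypersphere.
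\end{thm}

Each lift of the connecting sphere separates the universal cover of $M$ into two noncompact parts.
Hence this sphere is nontrivial in $\pi_{d-1}(M)$, and for $d=3$ it would be replaced by a minimal one thanks to the sphere theorem.
Note that Theorem \ref{thm:sum} assumes nothing about embeddedness, area or index.

The corresponding question for the theorem of Simon--Smith is whether every metric on $\Sp^d$ has an embedded minimal hypersphere of index at most one.
Maximo--Reiser--Semola \cite{MRS25} showed that, for $d \geq 4$, positive Ricci curvature does not bound the topology of a minimal hypersurface of index one.
The next theorem shows that hyperspheres of low index can be absent altogether.

\begin{thm}\label{thm:index}
Let $M$ be either $\Sp^4$ or a closed simply connected manifold of dimension $d \geq 5$, and let $I$ be a positive integer.
Then $M$ has a metric in which every embedded minimal hypersphere has Morse index at least $I$.
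When $d \geq 5$ the same holds for immersed minimal hyperspheres.
When $M = \Sp^d$, $d \geq 4$, the metric can be chosen with nonnegative sectional curvature.
\end{thm}

\begin{rem}
Theorem \ref{thm:index} excludes any existence theorem for embedded minimal hyperspheres in $\Sp^d$ with an index bound independent of the metric.
It does not decide whether some metric on $\Sp^d$ has no minimal hypersphere at all.
We leave this open, since our proof of Theorem \ref{thm:sum} needs a noncompact universal cover.
\end{rem}

Let us describe the proofs.
A Morse function whose critical points have index at most $d-2$ becomes, for a suitable metric, a barrier for minimal hypersurfaces.
For Theorem \ref{thm:index} we join two regions carrying such barriers by a long cylinder.
A minimal hypersurface then either covers a slice, or crosses the whole cylinder and has index at least proportional to its length.
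For Theorem \ref{thm:sum} we lift a simply connected minimal hypersurface to the universal cover, where negative curvature and a logarithmic potential confine it to the neck of the connected sum.
Barriers then push it into a smaller region, which is no longer simply connected.
When $d \geq 5$, a foliation by leaves of constant mean curvature reduces the problem to one variable, and the only remaining candidate has infinite fundamental group.
When $d=4$, the smaller region is the exterior of two parallel copies of a twist-spun knot, and we lift the hypersurface twice more before reaching a contradiction.

The main obstacle is that minimal hypersurfaces are abundant: for $3 \leq d \leq 7$ every closed Riemannian manifold contains infinitely many, by Song \cite{Son23}.
As we have no bound for the area of a minimal hypersphere, compactness arguments are not available.
The idea of forcing topology on a minimal surface by confining it goes back to Almgren--Thurston \cite{AT77}.
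The relation between mean convexity and handles of index at most $d-2$ is due to Lawson--Michelsohn \cite{LM84} and Sha \cite{Sha86}, and mean convex Morse functions are studied by Gromov \cite{Gro14}.
We also mention the outermost horizons of Schwartz \cite{Sch08}, which are products of spheres.

Section \ref{sec:defs} contains the definition of a barrier and the maximum principles we need.
Theorem \ref{thm:index}, which is the simpler of the two, is proved in Section \ref{sec:index}, and Theorem \ref{thm:sum} in Section \ref{sec:sum}.
The results from differential topology used along the way are collected in an appendix.

\section{Definitions and setup}\label{sec:defs}

Let $(M,g)$ be a Riemannian manifold of dimension $d \geq 4$.
By a \textit{closed minimal hypersurface} we mean a minimal immersion $\iota \colon \Sigma \to M$ of a closed connected $(d-1)$-manifold.
We say that $\Sigma$ lies in, meets or misses a set when $\iota(\Sigma)$ does, and we regard functions on $M$ as functions on $\Sigma$ by composition.
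If $\Sigma$ lies in a closed connected embedded hypersurface $N$, then $\iota \colon \Sigma \to N$ is a finite covering.

The mean curvature of a regular level set of a function $f$ is taken to be $H = \dv(\nabla f/|\nabla f|)$.
A boundary is \textit{strictly mean convex} if $H>0$ with respect to the outer normal.
We write $\tr_P$ for the trace of a bilinear form restricted to a subspace $P$.

\begin{defn}[Barrier]\label{def:barrier}
A $C^2$ function $f$ is a \textit{barrier} at $x \in M$ if $\tr_P \nabla^2 f > 0$ for every hyperplane $P \subset T_xM$ on which $df$ vanishes.
\end{defn}

At a regular point this says that the level set has $H>0$, while at a critical point it is a condition on all hyperplanes.
The pairs $(x,P)$ with $df|_P = 0$ form a closed subset of the Grassmann bundle, so the set of points at which $f$ is a barrier is open.

\begin{prp}\label{prp:max}
Let $\Sigma$ be a closed minimal hypersurface.
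\begin{enumerate}
\item[(i)] A function cannot have a local maximum on $\Sigma$ at a point where it is a barrier.
\item[(ii)] Suppose that $\max_\Sigma f = c$, that $f$ is smooth and regular near $\{f=c\}$, and that this level set has $H \geq 0$. Then $\Sigma$ lies in $\{f=c\}$.
\end{enumerate}
\end{prp}

\begin{proof}
At a local maximum $df$ vanishes on $T\Sigma$, and minimality gives $\tr_{T\Sigma} \nabla^2 f = \Delta_\Sigma f \leq 0$.
This is (i).
In (ii), the strong maximum principle for hypersurfaces \cite{Esc89} shows that the nonempty closed subset of $\Sigma$ where $f=c$ is also open.
\end{proof}

If $g$ is sufficiently close to a metric $g_0$ in $C^1$, comparing the two connections gives
\begin{equation}\label{eq:perturb}
\left| \tr^g_P \nabla_g^2 f - \tr^{g_0}_P \nabla_{g_0}^2 f \right| \leq c(d) \, \| g-g_0 \|_{C^1} \left( |df| + |\nabla_{g_0}^2 f| \right) ,
\end{equation}
where all norms refer to $g_0$.
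Hence a function which is a barrier on a compact set remains so for all $C^1$-close metrics.
Being pointwise, inequality \eqref{eq:perturb} also holds on covering spaces.

\section{Barriers from Morse functions and proof of Theorem \ref{thm:index}}\label{sec:index}

We begin by producing barriers through a conformal change.
Let $\vp \colon \R \to \R$ be smooth and let $g = e^{2\vp(f)} g_0$.
Then
\[
\nabla_g^2 f = \nabla_{g_0}^2 f - 2\vp'(f) \, df \otimes df + \vp'(f) |df|_{g_0}^2 \, g_0 ,
\]
so that on a hyperplane $P$ with $df|_P=0$ we have
\begin{equation}\label{eq:conformal}
e^{2\vp(f)} \tr^g_P \nabla_g^2 f = \tr^{g_0}_P \nabla_{g_0}^2 f + (d-1) \vp'(f) |df|_{g_0}^2 .
\end{equation}

\begin{lem}\label{lem:morse}
Let $V$ be a compact $d$-manifold, and let $f \colon V \to \R$ be a Morse function whose critical points are interior and have index at most $d-2$.
Suppose that a metric is given on a closed collar of $\p V$ containing no critical points.
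Then it has an extension $g_0$ to $V$ for which there is $\Lambda>0$ with the following property.
For every nondecreasing $\vp$, the function $f$ is a barrier for $e^{2\vp(f)}g_0$ wherever it is a barrier for $g_0$, and wherever $\vp'(f) \geq \Lambda$.
\end{lem}

\begin{proof}
Near each critical point choose coordinates with $f = c - |y|^2 + |z|^2$, and require $g_0 = d \, |dy|^2 + |dz|^2$.
At that point the Hessian has the eigenvalue $2$ at least twice and the eigenvalue $-2/d$ at most $d-2$ times.
Its trace on any hyperplane is thus at least $2 - 2(d-2)/d > 0$.
Extend $g_0$ arbitrarily to $V$.
The set where $f$ is not a barrier for $g_0$ is compact and contains no critical points, so $|df|_{g_0}$ has a positive lower bound there.
The claim now follows from \eqref{eq:conformal}.
\end{proof}

The next lemma counts the unstable directions of a hypersurface crossing a cylinder.
The estimate does not involve its area.

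\begin{lem}\label{lem:cylinder}
Let $(N,g_N)$ be a closed $(d-1)$-manifold with $\Ric \geq \kappa > 0$, and set $\ell := 2\pi/\sqrt{\kappa}$.
Suppose that $(M,g)$ contains the Riemannian product $N \times [0,I\ell]$.
Then every two-sided closed minimal hypersurface which meets all the slices $N \times \{t\}$ has Morse index at least $I$.
\end{lem}

\begin{proof}
Let $\nu$ be the unit normal of $\Sigma$.
Inside the cylinder the field $\p_t$ is parallel, so
\[
\Delta_\Sigma t = 0 , \qquad \Ric(\nu,\nu) \geq \kappa \left( 1 - \langle \nu, \p_t \rangle^2 \right) = \kappa |\nabla^\Sigma t|^2 .
\]
For $j = 0, \ldots, I-1$, let $\psi_j(t) := \sin(\pi(t-j\ell)/\ell)$ on $[j\ell,(j+1)\ell]$, extended by zero.
The vector field $\psi_j \psi_j' \nabla^\Sigma t$ is Lipschitz on $\Sigma$.
Integrating its divergence, we find
\[
\int_\Sigma (\psi_j')^2 |\nabla^\Sigma t|^2 = \frac{\pi^2}{\ell^2} \int_\Sigma \psi_j^2 |\nabla^\Sigma t|^2 = \frac{\kappa}{4} \int_\Sigma \psi_j^2 |\nabla^\Sigma t|^2 .
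\]
Denoting the second fundamental form by $A$, the second variation of area in the direction $\psi_j \nu$ is therefore
\[
\int_\Sigma (\psi_j')^2 |\nabla^\Sigma t|^2 - \left( |A|^2 + \Ric(\nu,\nu) \right) \psi_j^2 \leq - \frac{3\kappa}{4} \int_\Sigma \psi_j^2 |\nabla^\Sigma t|^2 .
\]
The last integral is positive, because $t|_\Sigma$ takes every value in $(j\ell,(j+1)\ell)$ and almost all of these values are regular.
Since the sets $\{\psi_j \neq 0\}$ are disjoint, the second variation is negative definite on the span of the $\psi_j \nu$.
\end{proof}

To apply the lemma we need a splitting $\Sp^d = T_- \cup_N T_+$ along a hypersurface which admits positive Ricci curvature and is not a sphere.
For $d \geq 5$ we take
\[
T_- = \Sp^2 \times \D^{d-2} , \qquad T_+ = \D^3 \times \Sp^{d-3} , \qquad N = \Sp^2 \times \Sp^{d-3} ,
\]
with $g_N$ the product of the unit round metrics.
For $d=4$ we use the action of $SO(3)$ on the unit sphere of traceless symmetric $3 \times 3$ matrices.
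Here $T_\pm$ are disc bundles over the two singular orbits, which are projective planes, and $N = SO(3)/(\Z_2 \times \Z_2)$ carries a metric $g_N$ of constant positive curvature.
In all cases $T_\pm$ are built from handles of index at most $d-2$.

\begin{proof}[Proof of Theorem \ref{thm:index}]
The complement $M_0$ of an open ball in $M$ is built from handles of index at most $d-2$.
This is clear for $\Sp^4$, and for $d \geq 5$ it follows by turning the decomposition of Theorem \ref{thm:handles} upside down.
Let $W_-$ be the boundary connected sum of $T_-$ and $M_0$, and let $W_+ := T_+$.
Then $M = W_- \cup_N W_+$.
There are Morse functions $f_\pm \colon W_\pm \to (-\infty,0]$, vanishing exactly on $N$, with all indices at most $d-2$ and no critical value in $[-1,0]$.

Identify $\{f_\pm \geq -1\}$ with $N \times [-1,0]$, and apply Lemma \ref{lem:morse} with the product metric on this collar.
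Choose $\vp$ such that $\vp = 0$ on $[0,\infty)$, $\vp'>0$ on $(-\infty,0)$, and $\vp' \geq \Lambda$ on $(-\infty,-1]$.
By the lemma and \eqref{eq:conformal}, $f_\pm$ is a barrier on $\{f_\pm<0\}$ for the conformal metric.
We obtain a smooth metric on $M$ by inserting the cylinder $N \times [0,L]$, with $L := I\ell$, between $W_-$ and $W_+$.
Extend the coordinate $t$ by $f_-$ on $W_-$ and by $L - f_+$ on $W_+$.

Let $\Sigma$ be a minimal hypersphere, assumed embedded if $d=4$.
By Proposition \ref{prp:max}(i) we have $\max_\Sigma t \geq 0$.
If this maximum belonged to $[0,L]$, then $\Sigma$ would cover a slice by Proposition \ref{prp:max}(ii).
This covering would be a diffeomorphism, because $\Sigma$ is embedded when $d=4$ and $N$ is simply connected when $d \geq 5$.
As $N$ is not a sphere, we conclude that $\max_\Sigma t > L$, and in the same way $\min_\Sigma t < 0$.
Thus $\Sigma$ meets every slice.
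It is two-sided since it is simply connected, and Lemma \ref{lem:cylinder} applies.

Suppose finally that $M = \Sp^d$.
The disc bundles $T_\pm$ have cohomogeneity one metrics of nonnegative sectional curvature which equal $g_N + dt^2$ near the boundary.
For $d \geq 5$ they are products of a round sphere with a rotationally symmetric cap, and for $d=4$ they are given by Grove--Ziller \cite[Section 2]{GZ00}.
Insert the same cylinder, and extend $t$ as a signed distance.
Its level sets are principal orbits, diffeomorphic to $N$, except for the two singular orbits, whose dimension is too small to contain $\Sigma$.
Their mean curvature satisfies $H' = -|A|^2 - \Ric(\p_t,\p_t) \leq 0$ and vanishes on $[0,L]$.
Hence $H \geq 0$ for $t \leq L$ and $H \leq 0$ for $t \geq 0$.
Proposition \ref{prp:max}(ii), applied to $\pm t$, again gives $\max_\Sigma t > L$ and $\min_\Sigma t < 0$, and we conclude as before.
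\end{proof}

\section{Proof of Theorem \ref{thm:sum}}\label{sec:sum}

We first describe the pieces from which simply connected minimal hypersurfaces will be expelled.
Let $(Y,g_Y)$ be a closed connected manifold of dimension $m \in \{d-1,d\}$, so that $m \geq 3$, with sectional curvature at most $-1$.
Fix a point $y \in Y$.
If $m=d$, let $Z := Y$.
If $m = d-1$, let $Z$ be the mapping torus of an isometry of $Y$ fixing $y$, with its locally product metric.
In both cases the distance to $y$ in $Y$ induces a function $s$ on $Z$.

Choose $R \in (0,1/2]$ smaller than the injectivity radius of $Y$ and such that $\nabla^2 s^2 \leq 3 g_Y$ on $\{s \leq R\}$, and set
\begin{equation}\label{eq:constants}
\eta := \frac{R^2}{24} , \qquad \e := R e^{-2/\eta} .
\end{equation}
Any smaller $R$ is also admissible, so we may use the same constants for finitely many choices of $Y$.

\begin{defn}[Block]\label{def:block}
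A \textit{block} is a compact manifold $B = \{s \geq \e\} \subset Z$ of the above form.
We call the metric inherited from $Z$ its \textit{model metric}, and $\{s \geq R/2\}$ its \textit{thick part}.
\end{defn}

Since $m \geq 3$, the universal cover of $B$ is the subset $\widetilde B = \{s \geq \e\}$ of $\widetilde Y \times \R^{d-m}$.
There $s$ is the distance in $\widetilde Y$ to the set of lifts of $y$.

\begin{lem}\label{lem:block}
Let $B$ be a block contained in the interior of a connected $d$-manifold $U$, and suppose that $\pi_1(B) \to \pi_1(U)$ is injective.
Let $g$ be a metric on $U$ whose restriction to $B$ is sufficiently close to the model metric in $C^1$.
Then every simply connected closed minimal hypersurface in $U$ misses the thick part of $B$.
\end{lem}

\begin{proof}
We first construct barriers on $\widetilde B$, pulled back from $\widetilde Y$.
Fix $o \in \widetilde Y$ and let $c := \cosh \dist(o,\cdot)$.
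The curvature of $\widetilde Y$ is at most $-1$ and is bounded below, so the Hessian comparison theorem gives a constant $K$ such that
\[
|dc| \leq c , \qquad c \, g_Y \leq \nabla^2 c \leq K c \, g_Y .
\]
For each lift $z$ of $y$ let $h_z := c/c(z)$.
On the closed ball of radius $R$ about $z$ we have $1/2 \leq h_z \leq 2$, because $R \leq 1/2$.
On the annulus $\mathcal A_z := \{ \e \leq \dist(z,\cdot) \leq R \}$ define
\[
u_z := h_z - \frac{s^2}{12} + \eta \log \frac{s}{R} .
\]
Using also $\nabla^2 s \geq (g_Y - ds \otimes ds)/s$, we obtain
\[
\nabla^2 u_z \geq \frac{1}{4} g_Y + \frac{\eta}{s^2} \left( g_Y - 2 \, ds \otimes ds \right) .
\]
Every hyperplane $P$ tangent to $\widetilde Y \times \R^{d-m}$ satisfies $\tr_P g_Y \geq m-1 \geq 2$ and $\tr_P (ds \otimes ds) \leq 1$.
For the model metric it follows that
\[
\tr_P \nabla^2 c \geq 2c , \qquad \tr_P \nabla^2 u_z \geq \frac12 .
\]
The first two derivatives of $c$ are bounded by a multiple of $c$, and those of $u_z$ are bounded independently of $z$.
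By \eqref{eq:perturb}, there is thus one $C^1$-neighbourhood of the model metric for which $c$ and all the $u_z$ are barriers on their domains.
We take $g$ in this neighbourhood.

Suppose that a simply connected closed minimal hypersurface $\Sigma$ meets the thick part of $B$, and lift it to the universal cover of $U$.
By the injectivity assumption, each component of the preimage of $B$ is a copy of $\widetilde B$.
Choose a copy whose thick part meets the lift, and let $S \subset \Sigma$ be the compact set of points mapped into this copy.
The points of $S$ with $s>\e$ are interior to $S$.

Let $p$ maximise $c$ on $S \cap \{s \geq R/2\}$.
By Proposition \ref{prp:max}(i) we must have $s(p) = R/2$, so $p$ projects into $\mathcal A_z$ for some $z$.
Let $S_z \subset S$ be the compact set of points projecting into $\mathcal A_z$.
From \eqref{eq:constants} we get
\[
u_z(p) = h_z(p) - \frac{R^2}{48} - \frac{R^2 \log 2}{24} > h_z(p) - \frac{R^2}{16} > 0 .
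\]
At the points of $S_z$ with $s=R$, the choice of $p$ gives $u_z \leq h_z(p) - R^2/12$.
At those with $s=\e$ we have $u_z \leq 2 + \eta \log(\e/R) = 0$.
Therefore $u_z$ attains its maximum over $S_z$ at a point with $\e<s<R$.
This is a local maximum on $\Sigma$, in contradiction with Proposition \ref{prp:max}(i).
\end{proof}

A hypersurface which misses the thick part of a block can be pushed further away, through any cobordism made of handles of low index.
Suppose that a closed manifold is decomposed along hypersurfaces as
\begin{equation}\label{eq:decomposition}
M = C \cup \bigcup_i \, (V_i \cup B_i) .
\end{equation}
Here the \textit{core} $C$ is compact with boundary components $N_i$, and each $B_i$ is a block.
Each $V_i$ is a cobordism from $N_i$ to $\p B_i$, obtained from a collar of $N_i$ by attaching handles of index at most $d-2$, possibly none.

\begin{lem}\label{lem:glue}
Let $g_C$ be a metric on $C$ with strictly mean convex boundary.
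There is a metric $g_*$ on $M$, equal to the model metric on each $B_i$ and to a constant multiple of $g_C$ on $C$, such that the following holds for every $g$ sufficiently close to $g_*$ in $C^1$.
If a closed minimal hypersurface of $(M,g)$ misses the thick part of $B_i$ for some $i$, then it misses $(V_i \cup B_i) \setminus N_i$.
\end{lem}

\begin{proof}
Identify a collar of $\p B_i$ in $V_i$ with the region $\{\e/2 \leq s \leq \e\}$ of the model, and extend $s$ and the model metric accordingly.
Let $V_i'$ be the union of $V_i$ with $\{s \leq R\} \subset B_i$, and let $V$ be the disjoint union of the $V_i'$.
The handle decompositions give a Morse function $f$ on $V$, with all indices at most $d-2$, which vanishes and is regular on $\p C$, equals $s$ on $\{s \geq \e/2\}$, and takes values in $(0,\e/2)$ elsewhere.

Extend $g_C$ slightly into $V$.
Since $\p C$ is strictly mean convex, there is $\delta \in (0,\e/2)$ such that $\{f \leq \delta\}$ is a collar on which $f$ is a barrier for this extension.
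On $\{f \geq \e/2\}$ the function $f=s$ is a barrier for the model metric, because its level sets have $H \geq (m-1)/s$.
Apply Lemma \ref{lem:morse} with these metrics on the two collars.
Choose a nondecreasing $\vp$ which is constant on $[0,\delta/2]$, satisfies $\vp' \geq \Lambda$ on $[\delta,\e/2]$, and vanishes on $[\e,R]$.
The metric $e^{2\vp(f)}g_0$ then extends smoothly by $e^{2\vp(0)}g_C$ on $C$ and by the model metrics on the blocks.
This defines $g_*$.
The function $f$ is a barrier for $g_*$ on the compact set $V$, and hence also for all $C^1$-close metrics.

Suppose that $\Sigma$ misses the thick part of $B_i$ but meets $(V_i \cup B_i) \setminus N_i$.
The maximum of $f$ on the part of $\Sigma$ lying in $V_i'$ then belongs to $(0,R/2)$.
It is thus a local maximum on $\Sigma$, which Proposition \ref{prp:max}(i) forbids.
\end{proof}

We shall use two cores, the first for $d \geq 5$ and the second for $d=4$.
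Both have strictly mean convex boundary.

\begin{lem}\label{lem:core}
Let $(C,g_C)$ be one of the following:
\begin{enumerate}
\item[(i)] $N \times [-1,1]$ with the metric $\cosh^2 t \, g_N + dt^2$, where $(N,g_N)$ is a closed connected $(d-1)$-manifold with infinite fundamental group;
\item[(ii)] the product $F \times \Sp^2$, where $F$ is the closed $1$-neighbourhood of the convex core of a hyperbolic pair of pants with three funnels.
\end{enumerate}
Then, for $g$ sufficiently close to $g_C$ in $C^3$, there is no simply connected closed minimal hypersurface in $(C,g)$.
\end{lem}

\begin{proof}
(i) The slice at height $t$ has mean curvature $(d-1)\tanh t$.
Fix $\alpha \in (0,1)$, and for small $w \in C^{2,\alpha}(N)$ let $\mathcal H(g,w) \in C^{0,\alpha}(N)$ be the mean curvature in the metric $g$ of the graph $\{t - w = 0\}$.
The map $\mathcal H$ is of class $C^1$ for $g$ in $C^3$ (cf.\ \cite{Whi91}).
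Its derivative in $w$ at $(g_C,0)$ is the invertible operator $-\Delta_N + d-1$.
The implicit function theorem gives $\lambda_0>0$ and, for $|\lambda| \leq \lambda_0$ and $g$ close to $g_C$, functions $w_\lambda$ depending in a $C^1$ way on $(\lambda,g)$ such that
\[
\mathcal H(g,w_\lambda) = \lambda .
\]
When $g=g_C$ these are the constants $\operatorname{artanh}(\lambda/(d-1))$.
So there is $\delta>0$ such that, for all $g$ close enough to $g_C$,
\[
\p_\lambda w_\lambda > 0 , \qquad w_{-\lambda_0} < -\delta , \qquad w_{\lambda_0} > \delta .
\]
The graphs are therefore disjoint and cover $\{|t| \leq \delta\}$.
We may also assume that $|t|$ is a barrier for $g$ on $\{|t| \geq \delta\}$.

A closed minimal hypersurface $\Sigma$ then lies in $\{|t|<\delta\}$.
Let $\lambda_+$ and $\lambda_-$ be the largest and the smallest parameter of a graph that it meets.
The function $t - w_{\lambda_+}$ has maximum $0$ on $\Sigma$, and its zero set has mean curvature $\lambda_+$.
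Hence $\lambda_+ \leq 0$ by Proposition \ref{prp:max}(i), and likewise $\lambda_- \geq 0$.
Thus $\Sigma$ is a finite cover of the graph of $w_0$, and its fundamental group is infinite.

(ii) The universal cover of $F$ is a convex subset $\widetilde F$ of the hyperbolic plane $\Hy^2$.
The function $c = \cosh \dist(o,\cdot)$ on $\Hy^2$ satisfies $|dc| \leq c$ and $\nabla^2 c = c \, g_{\Hy^2}$.
Hence $\tr_P \nabla^2 c \geq c$ for every hyperplane $P$ tangent to $\widetilde F \times \Sp^2$.
By \eqref{eq:perturb}, $c$ is a barrier on all of $\widetilde F \times \Sp^2$ for the lift of any metric $C^1$-close to $g_C$.
A simply connected closed minimal hypersurface would lift to this cover, and $c$ would attain a maximum on it, contrary to Proposition \ref{prp:max}(i).
\end{proof}

It remains to find these cores inside the neck of the connected sum.

\begin{proof}[Proof of Theorem \ref{thm:sum}]
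Scale negatively curved metrics on $X_\pm$ so that their curvature is at most $-1$, and let $B_\pm \subset X_\pm$ be the corresponding blocks, with $m=d$.
Below we construct a decomposition $\Sp^d = T_- \cup U \cup T_+$ along two connected hypersurfaces $N_\pm = \p T_\pm$, such that each $T_\pm$ has a handle decomposition with one $0$-handle and no $1$-handles.
Given this, let $V_\pm$ be $T_\pm$ minus the interior of its $0$-handle.
Read upside down, $V_\pm$ is obtained from a collar of $N_\pm$ by attaching handles of index at most $d-2$.
Replacing the two $0$-handles by $B_\pm$ gives
\begin{equation}\label{eq:neck}
M = X_- \# \Sp^d \# X_+ = B_- \cup V_- \cup U \cup V_+ \cup B_+ .
\end{equation}
The groups $\pi_1(B_\pm)$ are free factors of $\pi_1(M)$, so they inject into it.

\textit{The case $d \geq 5$.}
Let $T_\pm$ be two copies of the contractible manifold $T$ of Theorem \ref{thm:newman}, and let $U := \p T \times [-1,1]$.
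Their union is $\Sp^d$, and Theorem \ref{thm:handles} provides the required handle decompositions.
Then \eqref{eq:neck} is of the form \eqref{eq:decomposition}, with the core $C=U$ as in Lemma \ref{lem:core}(i).
Let $g_*$ be given by Lemma \ref{lem:glue}, let $g$ be sufficiently close to $g_*$ in $C^3$, and suppose that $\Sigma$ is a simply connected closed minimal hypersurface of $(M,g)$.
By Lemma \ref{lem:block}, applied in $M$, it misses the thick parts of $B_\pm$.
By Lemma \ref{lem:glue} it lies in $C$.
Since minimality is unaffected by scaling the metric, this contradicts Lemma \ref{lem:core}(i).

\textit{The case $d=4$.}
Let $\D^2 \times \Sp^2 \subset \Sp^4$ be a tubular neighbourhood of the knot of Theorem \ref{thm:zeeman}.
Its exterior is diffeomorphic to a block with $m=3$, and we write it as the union of a boundary collar $V_0$ and such a block $B_0$.
Choose disjoint closed discs $D_\pm$ in the interior of $\D^2$, and let $F$ be the pair of pants obtained by removing their interiors.
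Set
\[
T_\pm := D_\pm \times \Sp^2 , \qquad C := F \times \Sp^2 , \qquad U := C \cup V_0 \cup B_0 .
\]
Each $T_\pm$ consists of a $0$-handle and a $2$-handle.
Thus \eqref{eq:neck} is again of the form \eqref{eq:decomposition}, now with three blocks $B_-$, $B_+$, $B_0$, and with the core of Lemma \ref{lem:core}(ii).

The manifold $U$ is obtained by gluing $C$ to the knot exterior along $\p\D^2 \times \Sp^2$.
The circle $\p\D^2$ has infinite order in $\pi_1(C)$, being a boundary curve of $F$.
It also has infinite order in the knot group, since it generates the first homology of the exterior.
Hence $\pi_1(U)$ is the amalgamated product $\pi_1(C) *_{\Z} \pi_1(B_0)$, and $\pi_1(B_0) \to \pi_1(U)$ is injective.

Let $g_*$, $g$ and $\Sigma$ be as in the previous case.
Lemma \ref{lem:block} in $M$, followed by Lemma \ref{lem:glue} for the blocks $B_\pm$, shows that $\Sigma$ lies in $U$.
We can therefore apply Lemma \ref{lem:block} a second time, in $U$, to see that $\Sigma$ misses the thick part of $B_0$.
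By Lemma \ref{lem:glue} for the block $B_0$ it lies in $C$, and this contradicts Lemma \ref{lem:core}(ii).
\end{proof}

\begin{rem}
When $d=4$ the order of the steps matters.
The block $B_0$ lies in the simply connected neck, so its fundamental group dies in $M$.
It can be used only after $\Sigma$ has been confined to $U$.
\end{rem}

\appendix

\section{Results from differential topology}

We state here the three classical results used above.
The first is the elimination of handles of index one, due to Smale.
It follows from \cite[Theorem 8.1]{Mil65}, applied to the complement of an open ball.

\begin{thm}\label{thm:handles}
A compact simply connected smooth manifold of dimension $d \geq 5$, with or without boundary, has a handle decomposition with one $0$-handle and no $1$-handles.
\end{thm}

The second goes back to Newman \cite{New48}, and we recall the construction.

\begin{thm}\label{thm:newman}
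For every $d \geq 5$ there is a compact contractible smooth $d$-manifold $T$ whose boundary is connected with infinite fundamental group, and whose double is diffeomorphic to $\Sp^d$.
\end{thm}

\begin{proof}
Higman's group \cite{Hig51} is infinite and perfect, and has a presentation with four generators and four relations.
The presentation complex is therefore an acyclic two-dimensional polyhedron.
Embed it in $\Sp^d$, and let $T$ be the closure of the complement of a smooth regular neighbourhood.
As the codimension is at least three, $T$ is simply connected, and $\p T$ is connected with Higman's group as fundamental group.
By Alexander duality $T$ is acyclic, hence contractible.
After rounding corners, $T \times [0,1]$ is a contractible manifold of dimension at least six whose boundary, the double of $T$, is simply connected.
It is thus a ball by the $h$-cobordism theorem \cite[Section 9]{Mil65}.
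\end{proof}

The third combines theorems of Zeeman and Thurston.

\begin{thm}\label{thm:zeeman}
There are a smoothly embedded two-sphere in $\Sp^4$, a closed hyperbolic three-manifold $Y$, and an isometry $\sigma$ of $Y$ with a fixed point $y$, such that the exterior of the sphere is diffeomorphic to the mapping torus of $\sigma$ on the complement of a small open ball about $y$.
\end{thm}

\begin{proof}
By \cite{Zee65}, the exterior of the $k$-twist spin of a knot in $\Sp^3$, $k \geq 1$, fibres over the circle.
The fibre is the $k$-fold cyclic branched cover of the knot, minus an invariant ball about a branch point, and the monodromy generates the group of covering transformations.
For the figure-eight knot and $k$ large, the orbifold with cone angle $2\pi/k$ along the knot is hyperbolic, by hyperbolic Dehn filling \cite{Thu80}.
The branched cover is then a hyperbolic manifold on which the covering transformations act by isometries.
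\end{proof}

\end{document}
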